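\documentclass[prl,onecolumn]{revtex4-2}
\usepackage{amsmath,amssymb}

\begin{document}

\title{Localization length in one-dimensional systems with infinite-range hopping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the weak-disorder localization length of an infinite chain with translation-invariant hopping of infinite range. For hopping $n^{-\alpha}$ with any $\alpha>0$, $\alpha\neq1$, we prove that the Green function and the typical eigenstates at bulk energies have an exponential core with decay length $\xi=2v^2/\sigma^2\epsilon^2$, where $v$ is the group velocity and $\sigma^2\epsilon^2$ the variance of the potential. The Green function is log-normal up to the distance $\mu\xi\ln\xi$, with $\mu=\max(\alpha,2-\alpha)$, and follows the power law $x^{-\mu}$ beyond it. The result includes $\alpha<1$, where the finite-range formula has no limit.
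\end{abstract}
\maketitle

Weak disorder localizes a particle on a chain \cite{anderson,mott}. For nearest-neighbor hopping the localization length is known from perturbation theory \cite{thouless,kappus,derrida} and has been established rigorously \cite{pastur}. Sepehrinia \cite{sepehrinia} extended the perturbative calculation to any finite hopping range with one propagating channel and found
\begin{equation}\label{xi}
\xi=\frac{2v^2}{\sigma^2\epsilon^2},
\end{equation}
with $v=-2\sum_n nt_n\sin nk$. Infinite range was treated there by taking the limit of this formula. For $t_n\propto n^{-\alpha}$ the limit does not exist when $\alpha\le1$. When $\alpha>1$ it exists, but its meaning is unclear, since the infinite-range chain has no finite transfer matrix and its states do not decay exponentially at large distances.

Resonance counting places the border of localization at $\alpha=1$ \cite{anderson,levitov}. For nonrandom hopping, however, numerical and analytical arguments give localized bulk states on both sides of it, with tails $x^{-\max(\alpha,2-\alpha)}$ \cite{deng,nosov}. An exponential region preceding an algebraic tail has been discussed in related models \cite{botzung,tang}. Rigorous work concerns the spectral type and the tails. Pure point spectrum is known for $\alpha>1$ at strong disorder \cite{am,js2}, and at any disorder for $\alpha>8$ \cite{jm} and, recently, for $\alpha>3/2$ \cite{js1}. The last two proofs use rare barriers in the potential and do not determine a localization length.

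In this paper we work directly with the infinite chain and the full hopping. We map it exactly onto a nearest-neighbor chain with a nonlocal potential and control the nonlocal part at all distances. This proves that (\ref{xi}) governs both the Green function and the eigenstates for every $\alpha>0$ other than $1$, and it locates the crossover of the Green function to the algebraic tail. The results are Eqs.~(\ref{law}), (\ref{clt}) and (\ref{states}). Localization of the bulk states for $\alpha\le3/2$ is proved along the way.

\textit{Model}.
The Hamiltonian is
\begin{equation}
(H\psi)_x=\sum_{n\ge1}t_n(\psi_{x+n}+\psi_{x-n})+V_x\psi_x,\qquad V_x=\epsilon U_x ,
\end{equation}
with real $t_n$. The $U_x\in[-1,1]$ are independent and identically distributed, with $\langle U\rangle=0$, $\langle U^2\rangle=\sigma^2$ and a density of bounded variation, such as the box distribution. The hopping is defined as multiplication by $\mathcal E(p)=2\sum_nt_n\cos np$ in Fourier space and may be unbounded.

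We consider a compact interval $I$ of single-channel energies. For $E\in I$ the only solutions of $\mathcal E(p)=E$ are $\pm k$, and $v=\mathcal E'(k)$ stays away from $0$ and $\infty$. The wave number $k$ stays away from $0$, $\pi$ and $\pi/2$; at the last point (\ref{xi}) fails already for nearest neighbors \cite{kappus,derrida}. We define $\xi$ by (\ref{xi}) with this $v$, so that $\xi\asymp\epsilon^{-2}$. The poles of the free propagator are removed by writing
\begin{equation}\label{split}
\frac1{\mathcal E(p)-E}=\frac1{h(p)}+b(p),\qquad h(p)=2\tau(\cos p-\cos k),\qquad \tau=-\frac{v}{2\sin k}.
\end{equation}
Our only further assumption is that the Fourier coefficients of $b$ are a finite sum $b_n=\sum_le^{ip_ln}b_n^{(l)}$ with
\begin{equation}\label{hyp}
|\Delta^mb^{(l)}_n|\le C(1+|n|)^{-\mu-m},\qquad m=0,1,2,
\end{equation}
for some $\mu>1$, uniformly in $I$. Here $\Delta$ is the difference in $n$. We verify (\ref{hyp}) for specific hoppings at the end.

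We write $g\cdot f=\sum_ug_uf_u$, $|f|_r$ for the $\ell^r$ norm, $\|X\|_s=\langle|X|^s\rangle^{1/s}$ and $\omega_n=(1+|n|)^{-\mu}$. We fix $s$ with $\max(1/2,1/\mu)<s<1$. Then $\|\cdot\|_s^s$ is subadditive and $\sum_m\omega^s_{n-m}\omega_m^s\le C\omega_n^s$. The number $\delta>0$ is arbitrarily small, and $\epsilon$ is small depending on it. The notation $X\lesssim Y$ means $X\le\epsilon^{-C\delta}Y$ with $C$ independent of $\delta$. Exponents $c>0$ may depend on $\delta$, and $\vartheta$ denotes quantities smaller than every power of $\epsilon$.

We divide the chain into cells of $L=\lfloor\xi\rfloor$ sites and put $M=\lceil\ln^2\xi\rceil$. A box $\Lambda=(a,a')$ is a union of between $2$ and $M^3$ consecutive cells.

\textit{Mapping to nearest neighbors}.
Let $h$ and $B$ be the convolutions with symbols $h(p)$ and $b(p)$. If $(H-E)\psi=f$, then (\ref{split}) gives
\begin{equation}\label{map}
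h\phi=f-V\psi,\qquad\text{where}\quad \phi=\psi-B(f-V\psi).
\end{equation}
This is related to the matrix inversion trick of Ref.~\cite{nosov}. Its advantage is that $B$ acts on $\psi$ only through the small quantity $V\psi$.

Write $B=B_1+B_2$, where $B_1$ has coefficients $b_n\chi(n/L)$. Here $\chi$ is smooth and even, equals $1$ on $[-\frac12,\frac12]$ and vanishes outside $(-1,1)$. For $u$ in cell $n$ and $u'$ in cell $n'$,
\begin{equation}\label{modes}
B_2(u,u')=\sum_l\sum_{|m|\le2L}\lambda^{nn'}_{lm}e^{ip_{lm}(u-u')},\qquad p_{lm}=p_l+\frac{\pi m}{2L},\qquad|\lambda^{nn'}_{lm}|\le\frac{C\xi^{-\mu}\omega_{n-n'}}{1+m^2}.
\end{equation}
To see this, cut off each component of $B_2$ smoothly to a range of $4L$ values of $u-u'$, expand it in a Fourier series of period $4L$, and sum by parts twice using (\ref{hyp}). We may take the set $\{p_l\}$ symmetric. Let $e_{nlm}$ be $e^{ip_{lm}u}$ restricted to cell $n$, and put
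\[
Q_n(f)=\sum_{l,m}\frac{|e_{nlm}\cdot f|}{1+m^2}.
\]

Now restrict $h$, $V$ and $B_1$ to a box and define
\[
N=(1+B_1V)^{-1},\qquad R=(h+VN)^{-1},\qquad G_\Lambda=NRN^T+NB_1 ,
\]
extended by zero outside $\Lambda$. In $\Lambda$, Eq.~(\ref{map}) gives $\psi=N(\phi+B_11_\Lambda f+J)$, where $J=(B_2+B_11_{\Lambda^c})(f-V\psi)$. Solving for $\phi$, we obtain, whenever $R$ exists, the exact formula
\begin{equation}\label{exact}
\psi=G_\Lambda f+(1-G_\Lambda V)J-\tau NR\,(\phi_a\delta_{a+1}+\phi_{a'}\delta_{a'-1})\quad\text{in }\Lambda .
\end{equation}

\textit{Perturbation theory}.
We compare $R$ with $R^0=(h+\tilde V)^{-1}$, where $\tilde V=V-b_0V^2$ is local. For $R^0$ we use the phase method \cite{pastur}. Write a solution of $(h+\tilde V)y=0$ as $y_u=\operatorname{Im}Z_u$, $y_{u-1}=\operatorname{Im}(e^{-ik}Z_u)$, with $Z_u=r_ue^{i\theta_u}$. Then $Z_{u+1}=e^{ik}(Z_u+q_u\operatorname{Im}Z_u)$ with $q_u=2\tilde V_u/v$, so that
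\begin{align}
\ln(r_{u+1}/r_u)&=\tfrac12q_u\sin2\theta_u+\tfrac18q_u^2(1-2\cos2\theta_u+\cos4\theta_u)+O(\epsilon^3),\nonumber\\
\theta_{u+1}-\theta_u&=k-q_u\sin^2\theta_u+O(\epsilon^2).\label{phase}
\end{align}
Since $e^{4ik}\ne1$, summation by parts shows that the sums of $e^{2i\theta_u}$ and $e^{4i\theta_u}$ over $n$ steps are $O(1+\epsilon n)$. Also $\langle q^2\rangle/8=1/\xi+O(\epsilon^3)$. Hence
\begin{equation}\label{mart}
\ln(r_{u+n}/r_u)=n/\xi+\mathcal M_n+O(\epsilon^2+\epsilon^3n),
\end{equation}
where $\mathcal M_n$ is a martingale with increments $O(\epsilon)$ and total conditional variance $n/\xi+O(\epsilon^2+\epsilon^3n)$. The same holds for propagation to the left.

Let $y^-$ and $y^+$ be the solutions vanishing at $a$ and $a'$, respectively. For $x\le x'$,
\begin{equation}\label{R0}
|R^0(x,x')|=\frac2{|v|}\,\frac{r^+_{x'}}{r^+_x}\,\frac{|\sin\theta_x^-\sin\theta_{x'}^+|}{|\sin(\theta^+_x-\theta^-_x)|},
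\end{equation}
and $\theta_x^+$, $\theta_x^-$ are independent. After at least $L$ steps either phase satisfies, for any fixed $\theta$,
\begin{equation}\label{anti}
\Pr\{|\sin(\theta_x^\pm-\theta)|\le\varrho\}\le C\varrho^{1/3},\qquad\epsilon\le\varrho\le1 .
\end{equation}
Indeed, condition on all but the last $n=\lfloor\varrho^{4/3}L\rfloor$ steps. By (\ref{phase}), the remaining change of phase is a constant, plus a sum of independent terms with standard deviation $\asymp\varrho^{2/3}$, plus a remainder of root mean square $O(\varrho^{4/3})$. The remainder exceeds $\varrho$ with probability $O(\varrho^{1/3})$. The Berry--Esseen theorem applies to the sum with error $O(n^{-1/2})=O(\varrho^{1/3})$, which gives (\ref{anti}).

Azuma's inequality applied to (\ref{mart}) gives, with probability at least $1-\epsilon^c$,
\begin{equation}\label{LD}
|\ln(r^\pm_{x'}/r^\pm_x)\pm(x'-x)/\xi|\le\delta|x'-x|/\xi+\delta\ln\xi\qquad\text{for all }x,x'\in\Lambda .
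\end{equation}
Here each of the $O(M^6)$ pairs of cell endpoints fails with probability at most $\epsilon^c$, and each pair within a cell with probability $\vartheta$. By (\ref{anti}) we may also assume $|\sin(\theta^+-\theta^-)|\ge\epsilon^\delta$ at all cell endpoints. The Wronskian, proportional to $r^+r^-\sin(\theta^+-\theta^-)$, is constant, so this sine is at least $\epsilon^{C\delta}$ in modulus everywhere. Thus
\[
|R^0(x,x')|\lesssim w_{x-x'},\qquad w_x=e^{-(1-\delta)|x|/\xi}.
\]

Let $\|K\|_w$ be the largest row or column sum of $|K(x,x')|/w_{x-x'}$. In this submultiplicative norm $N=1+O(\epsilon)$ and
\[
K:=VN-\tilde V=-V(B_1-b_0)V+O(\epsilon^3).
\]
Since $\|R^0\|_w\lesssim\xi$, the size of $K$ alone does not make it a small perturbation. We need its random signs.

In each cell take the two solutions starting from $Z=1$ and $Z=i$ at its first site. Their values at $u$ depend only on the potential to the left of $u$, and by (\ref{mart}) all their moments are bounded. For such solutions $y,y'$ and intervals $P,P'$ in their cells, the sums
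\[
\sum_{u\in P}V_uy_ue^{ip_{lm}u},\qquad\frac1\epsilon\sum_{u\in P}V_uy_u\sum_{u'\in P',\,u'<u}B_1(u,u')V_{u'}y'_{u'}
\]
are martingales. By Burkholder's inequality \cite{hall} all their moments are bounded too. There are polynomially many such sums, so with probability $1-\vartheta$ all are at most $\epsilon^{-\delta}$ in modulus.

We call $\Lambda$ \emph{good} if this holds together with (\ref{LD}) and the bound on the sines. This event depends only on the potential in $\Lambda$ and has probability at least $1-\epsilon^c$.

In a good box, within a cell and on either side of $x$, the function $u\mapsto R^0(x,u)$ is a combination of the two solutions with coefficients $\lesssim w_{x-u}$. Summing over these pieces gives
\[
|(R^0Ve_{nlm})_x|\lesssim w_{x-nL},\qquad|(R^0KR^0)(x,x')|\lesssim\epsilon w_{x-x'}.
\]
Hence $\|(R^0K)^2\|_w\lesssim\epsilon$, and $R=[1-(R^0K)^2]^{-1}(R^0-R^0KR^0)$ exists. It follows that
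\begin{equation}\label{good}
|(G_\Lambda-B_1-R^0)(x,x')|+|(NR-R^0)(x,x')|\lesssim\epsilon w_{x-x'},\qquad|(G_\Lambda Ve_{nlm})_x|\lesssim w_{x-nL}.
\end{equation}

Insert (\ref{modes}) and (\ref{good}) in (\ref{exact}). If $x$ lies in cell $n$, at least $M$ cells from both ends of a good box, then
\begin{equation}\label{local}
|\psi_x-(G_\Lambda f)_x|\lesssim\xi^{-\mu}\sum_{n'}\omega_{n-n'}Q_{n'}(f-V\psi)+\vartheta\sum_u\omega_{x-u}(|\psi_u|+|f_u|).
\end{equation}
The last term collects the contributions from the ends of the box, which carry a factor $e^{-M/2}$. It also absorbs an extra source $i\eta\psi$ with $0<\eta\le e^{-M}$. Thus (\ref{local}) holds for $\psi=Gf$, where $G=(H-E-i\eta)^{-1}$.

\textit{Averaging over many sites}.
Boxes that are not good require an a priori bound. Let $D$ have at most $\xi^2$ sites, freeze the potential outside $D$, and let $f,g$ be supported in $D$. We show that for $i,j\in\{0,1\}$, any Borel set $S$ and any $0<s<1$,
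\begin{align}
\|U^ig\cdot GU^jf\|_s&\lesssim\epsilon^{-1}|g|_{4/3}|f|_{4/3},\label{apriori}\\
\langle\bar g\cdot1_S(H)g\rangle&\lesssim\big(\epsilon^{-1}|g|_{4/3}^2|S|\big)^s\qquad\text{if }|g|_2=1 .\label{wegner}
\end{align}
A bound of the type (\ref{apriori}) was obtained in Ref.~\cite{js1} for $s<2/3$. We need $s$ close to $1$.

Slicing the density horizontally represents $U$ as $\bar U+d\zeta$, with $\zeta$ uniform on $[-1,1]$ and independent of $(\bar U,d)$. Bounded variation gives $\langle1/d\rangle<\infty$. Set
\[
\gamma_u=\tfrac18\big[(|f_u|/|f|_{4/3})^{2/3}+(|g_u|/|g|_{4/3})^{2/3}\big],
\]
so that $|\gamma|_2\le1/4$. For $|t|\le1$ the map $\zeta_u\mapsto\zeta_u+t\gamma_u(1-\zeta_u^2)$ is a bijection of the cube. It sends $H$ to $H+tW$, with $W_u=\epsilon d_u\gamma_u(1-\zeta_u^2)\ge0$. The $m$th moment of its Jacobian $\prod_u(1-2t\gamma_u\zeta_u)$ is at most $\exp(2m^2|\gamma|_2^2)$. Changing variables and using H\"older's inequality, we get for $s<s'<1$ and any function $X$ of the potential
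\begin{equation}\label{flow}
\|X(V)\|_s^{s'}\le C\Big\langle\int_{-1}^1|X(V+tW)|^{s'}dt\Big\rangle .
\end{equation}

For a vector $\varphi$ supported where $W>0$, the function $\Phi(t)=\bar\varphi\cdot(H+tW-E-i\eta)^{-1}\varphi$ is bounded and analytic for $\operatorname{Im}t\le0$, with $\operatorname{Im}\Phi\ge0$. Put $\Gamma=\sum_u|\varphi_u|^2/W_u$. The Schwarz inequality gives $|\Phi(-i)|^2\le\Gamma\operatorname{Im}\Phi(-i)$, so $|\Phi(-i)|\le\Gamma$. The Poisson formula for $\operatorname{Re}(-i\Phi)^{s'}$ and for $\operatorname{Im}\Phi$ then yields
\[
\int_{-1}^1|\Phi|^{s'}dt\le C\Gamma^{s'},\qquad\int_{-1}^1\bar\varphi\cdot1_S(H+tW)\varphi\,dt\le C\Gamma|S| .
\]
If $|\varphi_u|\le|f_u|/|f|_{4/3}+|g_u|/|g|_{4/3}$, then $\sum_u|\varphi_u|^2/\gamma_u\le C$, and subadditivity gives $\langle\Gamma^{s'}\rangle\le C\epsilon^{-s'}|D|^{1-s'}$. Take $s'$ close to $1$. The factors $U^i,U^j$ are affine in $t$ with bounded coefficients, so (\ref{flow}) and polarization give (\ref{apriori}). For (\ref{wegner}) use (\ref{flow}), Jensen's inequality, and $X\le X^s$ for $0\le X\le1$.

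\textit{Infinite chain}.
We now use fractional moments \cite{am}, decoupling by resampling the potential as in Ref.~\cite{aenss}. Let $\psi=GU^jf$, with $f$ nonrandom, supported in cell $0$ and $|f|_{4/3}=1$. Let $F_n$ be the supremum of $\epsilon\|U^ig\cdot\psi\|_s$ over $i\in\{0,1\}$ and nonrandom $g$ in cell $n$ with $|g|_{4/3}=1$. By (\ref{apriori}), $F_n\lesssim1$.

For $|n|>M(M+1)$, let $\Lambda_m$ consist of the cells within $mM$ of cell $n$, for $1\le m\le M+1$. For a given $m\le M$, let $V'$ be $V$ redrawn independently in $\Lambda_m$, and let $\psi'$ be the corresponding solution. Let $\mathcal A_m$ be the event that, given $V$, the box $\Lambda_{m+1}$ is good for $V'$ with probability at least $1/2$. It depends only on $V$ in $\Lambda_{m+1}\setminus\Lambda_m$. The $\mathcal A_m$ are therefore independent, and each has probability at least $1/2$ by Markov's inequality.

On $\mathcal A_m$ we may insert, at the cost of a factor $2$, the indicator $\mathbf 1'$ that $\Lambda_{m+1}$ is good for $V'$. We have $\psi=\psi'-G(V-V')\psi'$, and neither $\psi'$ nor $\mathbf 1'$ depends on $V$ in $\Lambda_m$. Averaging over those variables with (\ref{apriori}) gives
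\[
\epsilon\|1_{\mathcal A_m}U^ig\cdot\psi\|_s\lesssim\epsilon\xi^{3/4}\big\|\mathbf 1'\max_{\Lambda_m}|\psi'|\big\|_s .
\]
We bound the maximum by (\ref{local}). Since $V'$ has the law of $V$, we have $\|Q_{n'}(V'\psi')\|_s\le C\xi^{3/4}F_{n'}$, while $Q_0(U^jf)\le C\xi^{1/4}$. The total prefactor is $\epsilon\xi^{3/4}\xi^{-\mu}\xi^{3/4}\asymp\xi^{1-\mu}$.

The event that no $\mathcal A_m$ occurs has probability at most $2^{-M}$ and depends only on $V$ in $\Lambda_{M+1}$. Redraw all of $\Lambda_{M+1}$, and use H\"older's inequality and (\ref{apriori}) with an exponent larger than $s$. This event then contributes at most $\vartheta\sum_{|n'-n|\le M(M+1)}F_{n'}^s$ to $F_n^s$. Altogether,
\[
F_n^s\lesssim\xi^{(1-\mu)s}\Big(\omega_n^s+\sum_{n'}\omega^s_{n-n'}F^s_{n'}\Big),\qquad|n|>M(M+1).
\]
For the remaining $n$ we have $F_n\lesssim\omega_n$ directly. Because $\mu>1$ and $F_n$ is bounded, the iteration converges and gives $F_n\lesssim\omega_n$ for all $n$. Thus, for $g$ in cell $n$ and $f$ in cell $n'$,
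\begin{equation}\label{FM}
\|U^ig\cdot GU^jf\|_s\lesssim\epsilon^{-1}\omega_{n-n'}|g|_{4/3}|f|_{4/3},
\end{equation}
uniformly in $0<\eta\le e^{-M}$.

In particular $\lim_{\eta\to0}|G\delta_x|_2<\infty$ almost surely for each $E\in I$ and each $x$. So $G\delta_x$ exists at $\eta=0$, and our moment bounds pass to this limit by Fatou's lemma. By the Simon--Wolff theorem \cite{sw}, finiteness of this limit for almost all $E\in I$ and almost all potentials implies that the spectrum in $I$ is almost surely pure point.

The spectrum in $I$ is also simple, by a standard argument (see Ref.~\cite{js2}). A degenerate eigenvalue has an eigenvector vanishing at any given site $x$. It therefore remains an eigenvalue when $U_x$ is redrawn. By (\ref{wegner}), the countable set of such eigenvalues has no spectral weight at $x$.

\textit{Green function}.
Let $x\ge\xi$; negative $x$ is symmetric. Take boxes $\Lambda$ and $\Lambda'$ of $4M+1$ cells centered at $x$ and $0$, and let $\mathbf 1$ indicate that both are good. For $e=e_{nlm}$ we have $e\cdot VG\delta_0=(GVe)_0$. Apply (\ref{local}) in $\Lambda'$ with $f=Ve$. Equation (\ref{FM}) gives $\|Q_{n'}(Ve-VGVe)\|_s\lesssim\xi\omega_{n-n'}$, and with (\ref{good}) we find
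\begin{equation}\label{charge}
\|\mathbf 1Q_n(VG\delta_0)\|_s\lesssim\omega_n .
\end{equation}
A second use of (\ref{local}), in $\Lambda$ with $f=\delta_0$, gives
\begin{equation}\label{compare}
\|\mathbf 1[G(x,0)-G_\Lambda(x,0)]\|_s\lesssim x^{-\mu}.
\end{equation}
Both bounds persist if $0$ and $x$ are displaced by up to two cells. Moreover $|G_\Lambda(x,0)|\lesssim w_x\lesssim e^{-x/\xi}+x^{-\mu}$, which bounds $G$ from above at all distances.

Fix $\nu>0$, take $\delta\ll\nu$, and let $x\le(\mu-\nu/2)\xi\ln\xi$. Equations (\ref{R0})--(\ref{LD}) give $|R^0(x,0)|\gtrsim e^{-x/\xi}$ with probability at least $1-\epsilon^c$. By (\ref{good}) and (\ref{compare}), $G(x,0)=R^0(x,0)[1+O(\epsilon^c)]$ with such probability. The logarithms of the sines in (\ref{R0}) are bounded in probability by (\ref{anti}). The distribution of $\ln|G|$ thus follows from (\ref{mart}) and the martingale central limit theorem \cite{hall}.

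For $x\ge(\mu-\frac12)\xi\ln\xi$ we isolate the tail by applying $h$ on both sides of $G$. With $A=1+hB$, Eq.~(\ref{map}) reads $hG=A(1-VG)$. Combining this with its transpose,
\[
hGh=h+h^2B-AVA+AVGVA .
\]
The $(x,0)$ entry of $AVA$ is $O(\epsilon x^{-\mu})$. In the last term split each $A$ into $1+hB_1$ and $hB_2$, and take the norm $\|\mathbf 1\,\cdot\,\|_s$ of the $(x,0)$ entry. The part without $B_2$ is $\lesssim\epsilon^2(w_x+x^{-\mu})\lesssim\epsilon x^{-\mu}$ by (\ref{compare}). The parts with one $B_2$ are $\lesssim\epsilon x^{-\mu}$ by (\ref{modes}) and (\ref{charge}). The part with two is $\lesssim\xi^{1-\mu}x^{-\mu}$ by (\ref{modes}) and (\ref{FM}). So, with probability at least $1-\epsilon^c$,
\[
(hGh)(x,0)=(h^2B)(x,0)+O(\epsilon^cx^{-\mu}).
\]
If $n^\mu b_n$ has a nonzero limit, the right side has modulus at least $x^{-\mu}/C$, because $h(0)\ne0$. The left side is at most a constant times the local envelope $\mathcal G(x)=\max_{|i|,|j|\le1}|G(x+i,j)|$.

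We have proved the following for each $E\in I$ and $\nu>0$.

(\textit{i}) There is $c>0$ such that, for small $\epsilon$ and every $|x|\ge\xi$, with probability at least $1-\epsilon^c$,
\begin{equation}\label{law}
\xi^{-\nu}\le\frac{\mathcal G(x)}{e^{-|x|/\xi}+|x|^{-\mu}}\le\xi^{\nu}.
\end{equation}
For $|x|>(\mu-\nu)\xi\ln\xi$ the lower bound assumes that $n^\mu b_n$ has a nonzero limit.

(\textit{ii}) If $\epsilon\to0$ and $|x|/\xi\to\infty$ with $|x|\le(\mu-\nu)\xi\ln\xi$, then in distribution
\begin{equation}\label{clt}
\frac{\ln|G(x,0)|+|x|/\xi}{\sqrt{|x|/\xi}}\longrightarrow\mathcal N(0,1).
\end{equation}

\textit{Eigenstates}.
Eigenvalues are correlated with the potential, so results at fixed energy do not automatically describe eigenstates. We give a set of normalized real eigenstates with $E\in I$ the weight $\langle\sum_\psi\psi_0^2\rangle$. The total weight is the number of states per site in $I$, which has a positive limit as $\epsilon\to0$. By translation invariance, weights are unchanged if the origin is moved to a site $u$ drawn with probability $\psi_u^2$. Below we discard sets whose weight is at most a positive power of $\epsilon$. Choose $\kappa>0$ much smaller than $\delta$ and than the exponent $c$ for good boxes, and put $\ell=\lfloor\epsilon^{-2+2\kappa}\rfloor$.

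First we show that eigenstates are plane waves on the scale $\ell$. Divide $I$ into windows of width $\asymp\epsilon^2$. For $E$ in a window with center $E_0$ and wave number $k_0$, use (\ref{map}) at $E_0$ with $f=(E-E_0)\psi$. With $\hat\psi_u=(\sum_{u'}\omega_{u-u'}\psi_{u'}^2)^{1/2}$ this gives
\[
|\phi_u-\psi_u|\le C\epsilon\hat\psi_u,\qquad|((h+V)\phi)_u|\le C\epsilon^2\hat\psi_u .
\]
Call a site regular if, for all windows, the transfer matrices of $h+V$ within $4\ell$ of it differ from those of $h$ by at most $\epsilon^{\kappa/2}$. By Burkholder's inequality the differences are $O(\epsilon^\kappa)$ in every moment, so a site is irregular with probability $\vartheta$. Moving the origin as above, we may assume that $0$ is regular and that irregular sites carry at most $\epsilon$ of $\sum\psi_u^2$.

Let $D$ be an interval of at least $\ell$ sites within $4\ell$ of a regular site, and write $|\cdot|_D$ for the norm in $\ell^2(D)$. Variation of constants gives, for some complex $Z$,
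\begin{equation}\label{wave}
\phi_u=\operatorname{Im}(Ze^{ik_0u})+O\big(\epsilon^{\kappa/2}|Z|+\epsilon^2\sqrt\ell\,|\hat\psi|_D\big),\qquad u\in D .
\end{equation}
Let $g_\pm$ be the normalized waves $e^{\pm ik_0u}$ on $D$, which are nearly orthogonal. Projecting (\ref{wave}) on them gives
\begin{equation}\label{project}
|\psi|_D^2+\ell\max_D\phi_u^2+\ell|Z|^2\le C\sum_\pm|g_\pm\cdot\psi|^2+C\epsilon^{4\kappa}|\hat\psi|_D^2 .
\end{equation}

Next we pass from fixed energies to eigenvalues. Let $H'$ be $H$ with the potential redrawn in $D_0=[-\ell,\ell]$. Let $S\subset I$ be a set determined by $H'$, with $\Pr\{E\in S\}\le\epsilon^c$ for each $E$. Bound $\psi_0^2$ by (\ref{project}) with $D=D_0$, and use $\sum_\psi\hat\psi_u^2\le C$. In each window apply (\ref{wegner}), with its loss taken as $\epsilon^{-\kappa}$, and then Jensen's inequality. The states with $E\in S$ have weight at most
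\[
C\epsilon^{-2-\kappa}\ell^{-1}\big(\epsilon^{-1}\ell^{1/2}\epsilon^{2+c}\big)^s+C\epsilon^{4\kappa}\le C(\epsilon^{cs-3\kappa}+\epsilon^{4\kappa}).
\]
Thus a property that $H'$ has at fixed energy with probability $1-\epsilon^c$ may be assumed at the eigenvalue $E$ of $H$. In particular, we may assume that $G'=(H'-E)^{-1}$ exists on all $\delta_x$.

We use this to exclude distant parts of $\psi$. Divide the region $|x|>x_*=3M\xi$ into intervals of length $\ell$, and let $g$ run over their waves $g_\pm$, of which there are $O(\epsilon^{-2\kappa})$ per cell. Let $\mathbf 1$ indicate that $\Lambda'$ is good for $H'$. For $g$ meeting cell $n$, Eqs.~(\ref{local}) and (\ref{FM}) give
\[
\|\mathbf 1\max_{D_0}|G'g|\,\|_s\lesssim\xi^{1-\mu}\omega_n .
\]
We may therefore assume $\sum_g\max_{D_0}|G'g|\le\epsilon^{\mu-1}$. Now $g\cdot\psi=G'g\cdot(V'-V)\psi$ and $|(V'-V)\psi|_1\le C\epsilon\sqrt\ell\le C$. Summing (\ref{project}) over the intervals that contain a regular site, we get
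\begin{equation}\label{far}
\sum_{|x|>x_*}\psi_x^2\le C\epsilon^{4\kappa}.
\end{equation}

This fixes the amplitude near the origin. For a given $\psi$, the choices of origin for which (\ref{far}) holds lie within $2x_*$ of each other. Those with $\psi_u^2<\epsilon^{2+\kappa}$ carry at most $CM\epsilon^\kappa$ of $\sum\psi_u^2$. So we may assume $|\psi_0|\ge\epsilon^{1+\kappa/2}$.

Use (\ref{wave}) and (\ref{project}) on $[-4\ell,4\ell]$. There $|Z|$ and $|\psi_u|$ are $O(\epsilon^{1-\kappa})$, and the last error in (\ref{wave}) is $O(\epsilon^{1+\kappa})$. For $|u|\le2\ell$ it follows that $\hat\psi_u=O(\epsilon^{1-\kappa})$. Hence $\phi_u-\psi_u=O(\epsilon^{2-\kappa})$, whether $\phi$ is defined at $E_0$ or at $E$. Consequently $|Z|\ge\epsilon^{1+\kappa/2}/C$, and for $a=\ell$ or $a=\ell+1$,
\[
\epsilon^{1+\kappa/2}/C\le|\phi_a|\le C\epsilon^{1-\kappa}.
\]

Finally, apply (\ref{exact}) at energy $E$, with $f=0$, in a box of $5M$ cells starting at $a+1$. This box lies outside $D_0$, so we may assume it is good for both values of $a$. Normalization gives $Q_n(V\psi)\le C\epsilon\sqrt L\le C$. The part of $B_11_{\Lambda^c}V\psi$ at the left end has $\ell^1$ norm at most
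\[
C\epsilon\Big[\sum_{0\le n<L}(1+n)^{2-2\mu}\Big]^{1/2}\le C\epsilon^\beta,\qquad\beta=\min(\tfrac12,\mu-1).
\]
Since $-\tau R^0(x,a+1)=y^+_x/y^+_a$, Eq.~(\ref{good}) gives
\[
|\psi_x-\phi_a\,y^+_x/y^+_a|\lesssim\epsilon^{1+\beta}w_x+\xi^{-\mu},\qquad a+L<x\le x_* .
\]
The main term is $\lesssim\epsilon w_x$. On one of the sites $x$, $x+1$ its modulus is at least $|\phi_a|r^+_{x+1}/Cr^+_{a+1}$, which is bounded below by (\ref{LD}). The same argument applies to the left.

Taking $\delta\ll\nu$ and using (\ref{far}), we arrive at the third result.

(\textit{iii}) For every $\nu>0$ there is $c>0$ such that, for small $\epsilon$, all eigenstates in $I$ except a set of weight at most $\epsilon^c$ satisfy $\sum_{|x|>\nu\xi\ln\xi}\psi_x^2\le\epsilon^c$ and
\begin{equation}\label{states}
\xi^{-\nu}\le\frac{(\psi_x^2+\psi_{x+1}^2)^{1/2}}{\xi^{-1/2}e^{-|x|/\xi}}\le\xi^\nu\qquad\text{for all }\ 2\xi\le|x|\le(\mu-\tfrac12-\nu)\xi\ln\xi .
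\end{equation}
Here $\xi$ is evaluated at the eigenvalue. The amplitude falls by a fixed power of $\xi$ over this range and $\nu$ is arbitrary, so (\ref{states}) determines the decay length including the constant in (\ref{xi}).

\textit{Exponential hopping}.
For finite-range or exponentially decaying $t_n$, the dispersion is smooth. The poles cancel in (\ref{split}), so $b$ is smooth and (\ref{hyp}) holds for every $\mu$. At the single-channel energies considered here, (\ref{clt}) and (\ref{states}) then hold up to any fixed multiple of $\xi\ln\xi$, in agreement with Ref.~\cite{sepehrinia}.

\textit{Power-law hopping}.
For $t_n=t_0n^{-\alpha}$, the representation $n^{-\alpha}=\Gamma(\alpha)^{-1}\int_0^\infty y^{\alpha-1}e^{-ny}dy$ gives the known expression
\begin{equation}\label{vel}
v=-\frac{t_0\sin k}{\Gamma(\alpha)}\int_0^\infty\frac{y^{\alpha-1}\sinh y}{(\cosh y-\cos k)^2}\,dy .
\end{equation}
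It is finite and nonzero for $0<k<\pi$ and all $\alpha>0$, so the whole band has a single channel.

The dispersion is smooth except at $p=0$. Its singular part there is a nonzero multiple of $|p|^{\alpha-1}$, with an extra factor $\ln|p|$ for odd integer $\alpha$. Leave odd $\alpha$ aside for the moment. Then $b$ is a smooth function plus a term whose $m$th derivative is $O(|p|^{\mu-1-m})$ for all $m$, where
\begin{equation}
\mu=\max(\alpha,2-\alpha).
\end{equation}
Splitting the Fourier integral at $|p|\sim1/n$ and integrating by parts gives $b_n=O(n^{-\mu})$. Each difference in $n$ multiplies the symbol by $e^{ip}-1$ and gains one power. This proves (\ref{hyp}).

For odd $\alpha\ge3$, the term of $b$ linear in the singular part is, up to a smooth function, a smooth multiple of $\mathcal E(p)$. It obeys (\ref{hyp}) because $t_n$ does, and the rest obeys the derivative bound above. In every case the leading singularity gives $n^\mu b_n$ a nonzero limit. Thus (\textit{i})--(\textit{iii}) hold in full for all $\alpha>0$, $\alpha\ne1$.

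For $\alpha>1$ this reconciles the exponential localization of Ref.~\cite{sepehrinia} with the algebraic localization of Refs.~\cite{deng,nosov}. They are the two terms of (\ref{law}), which cross at $|x|\simeq\alpha\xi\ln\xi$. The form of the bulk result does not change at $\alpha=3/2$, the exponent associated with a transition at the band edge \cite{rodriguez}.

For $\alpha<1$ the series $\sum_nnt_n\sin nk$ diverges. Nevertheless the states have an exponential core, whose length is (\ref{xi}) with the velocity (\ref{vel}). The condition $nt_n\to0$ obtained in Ref.~\cite{sepehrinia} is therefore not necessary for a well-defined localization length.

The same verification of (\ref{hyp}) applies to modulated hopping $t_0n^{-\alpha}\sin np_0$ with $\alpha>1$, whose singular points are $\pm p_0$. It covers single-channel intervals $I$ as above that do not contain $\mathcal E(p_0)$.

\textit{Conclusions}.
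We have proved that $\xi=2v^2/\sigma^2\epsilon^2$ is the weak-disorder localization length of chains with infinite-range hopping under the condition (\ref{hyp}), which allows nonsummable hopping. It is the decay length of the core of both the Green function and the typical eigenstates. For power-law hopping, Eq.~(\ref{law}) gives the typical Green function at every distance beyond $\xi$, up to an arbitrarily small power of $\xi$. The proof requires weak disorder, with a threshold depending on the hopping, the distribution of $U$ and the interval $I$. It does not cover $\alpha=1$, the band edges, $k=\pi/2$, energies of infinite velocity, or several propagating channels.

\end{document}
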